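\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\cn}{\mathbb{C}^n}
\newcommand{\p}{\partial}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Boundary regularity without pseudoconvexity]{Boundary regularity of proper holomorphic maps without pseudoconvexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Throughout this paper $\Omega$ and $\Omega'$ are bounded domains in $\cn$ with $C^\infty$ boundaries. Neither is assumed to be pseudoconvex. We write $\delta$ and $\delta'$ for the distances to $b\Omega$ and $b\Omega'$. The symbol $\p^\alpha$ always means a derivative in $z_1,\dots,z_n$ alone, with no $\bar z_j$ involved. For a holomorphic function $f$ on $\Omega$ with values in a separable Hilbert space we put
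\begin{equation}\label{nabla}
|\nabla^s f|^2:=\sum_{|\alpha|=s}\frac{s!}{\alpha!}\,|\p^\alpha f|^2 .
\end{equation}
Then $f$ lies in the Sobolev space $W^s(\Omega)$ when $|\nabla^jf|\in L^2(\Omega)$ for all $j\le s$. [The coefficients are those of \cite{FKP}. They make (\ref{nabla}) invariant under unitary changes of coordinates.] The norm of $L^2(\Omega\cap V)$ is written $\|\cdot\|_V$.

Let $\varrho$ be a defining function for $\Omega$. The {\em type} of a boundary point, in the sense of D'Angelo \cite{DA}, is the supremum of $\ord(\varrho\circ\gamma)/\ord(\gamma-\gamma(0))$ over all nonconstant germs of holomorphic curves $\gamma$ through that point. The domain is of {\em finite type} if this number is finite at each boundary point.

Now let $F:\Omega\to\Omega'$ be a proper holomorphic map. The problem we address is whether
\begin{equation}\label{problem}
F\in C^\infty(\overline\Omega).
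\end{equation}

Fefferman \cite{Fe} proved (\ref{problem}) for biholomorphic maps of strongly pseudoconvex domains. Bell and Ligocka \cite{BL}, \cite{Be} derived his theorem from Condition R, the requirement that the Bergman projection preserve $C^\infty(\overline\Omega)$. Bell and Catlin \cite{BC}, and Diederich and Forn\ae ss \cite{DF2}, then obtained (\ref{problem}) when both domains are pseudoconvex and $\Omega$ satisfies Condition R. By Catlin's estimates \cite{Ca} this covers pseudoconvex domains of finite type. It is one of the chief applications of the $\dbar$-Neumann problem to function theory.

Condition R can fail, however. Barrett \cite{Ba1} gave a nonpseudoconvex example and Christ \cite{Ch} a pseudoconvex one. The latter led Fontana, Krantz and Peloso \cite{FKP} to pose the $\dbar$-Neumann problem in the $W^s$ inner product, in the hope of finding better behaved canonical solutions. Other substitutes for the Bergman projection appear in work of Kohn \cite{Ko}, Boas \cite{Bo} and McNeal \cite{Mc}. Much less is known about (\ref{problem}) once pseudoconvexity is given up. The method of \cite{BL} handles biholomorphic maps when both domains satisfy Condition R. Lempert \cite{Le} obtained regularity theorems under additional hypotheses on the domains or on the a priori smoothness of the map. For real analytic boundaries the reflection principle is available, and with it Diederich and Pinchuk proved extension when $n=2$ \cite{DP1}, and in every dimension for maps continuous on $\overline\Omega$ \cite{DP2}.

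We show that pseudoconvexity can be dropped from the finite type theorem. {\em If $\Omega$ is of finite type, then every proper holomorphic map of $\Omega$ onto a smoothly bounded domain is smooth up to the boundary} (Theorem \ref{finitetype}). For arbitrary $\Omega$ and $\Omega'$ we reduce (\ref{problem}) to a topological condition on $F$ (Theorem \ref{main}). In particular, {\em a biholomorphic map between any two smoothly bounded domains extends to a diffeomorphism of the closures as soon as the map or its inverse extends continuously}.

The proofs use no estimates for $\dbar$ and no projection. As in \cite{FKP} we change the Hilbert space, but we do so in the values of the functions. We estimate the Sobolev norms of a single function with values in Fock space, whose components are $t^{|\alpha|/2}(\alpha!)^{-1/2}F^\alpha\det F'$. The large parameter $t$ plays the part that it has in Kohn's weighted theory \cite{Ko}, although the weight now has the opposite sign. We begin, in Section 2, by comparing $\delta'\circ F$ with $\delta$. Section 3 contains the Sobolev estimates and Section 4 the application to finite type.

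\section{The distance to the boundary}

This section is devoted to the following estimate.

\begin{thm}\label{distance}
Let $F:\Omega\to\Omega'$ be a proper holomorphic map. There are constants $C,\eta>0$ such that, on $\Omega$,
$$
\delta'\circ F\le C\delta^{\eta}\qquad\text{and}\qquad \delta\le C(\delta'\circ F)^{\eta}.
$$
\end{thm}

We use the following standard facts, see \cite[Ch.~15]{Ru}. Put $u:=\det F'$. The map $F$ is open and onto, and its critical values form a proper analytic subset $Z$ of $\Omega'$. Over $\Omega'\setminus Z$ it is a covering with a finite number $d$ of sheets, while points of $Z$ have fewer than $d$ preimages. We denote the local inverses by $G_1,\dots,G_d$ and put $U_k:=\det G_k'$. A change of variables shows that $u\in L^2(\Omega)$ and $\sum_k|U_k|^2\in L^1(\Omega')$. Square integrable holomorphic functions extend across $Z$, and so do plurisubharmonic functions that are bounded above.

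We also use an elementary observation. Given $m$ vectors in $\cn$, there is a linear form $\ell$ of norm one with $|\ell(v)|\ge c(n,m)|v|$ for each of them, where $c(n,m)>0$.

\begin{proof}[Proof of Theorem \ref{distance}]
We first construct a plurisubharmonic barrier on an arbitrary smoothly bounded domain, and then apply the Hopf lemma.

For $z\in\Omega$, let $R(z)$ be the radius of the largest ball centered at $z$ that lifts univalently to the envelope of holomorphy of $\Omega$. By the classical theory of envelopes \cite{JP}, the function $R$ is locally Lipschitz with constant $1$, it satisfies $\delta\le R\le\diam\Omega$, and $-\log R$ is plurisubharmonic. Moreover, the germ at $z$ of a bounded holomorphic function on $\Omega$ extends to $B(z,R(z))$ with the same bound. We claim that there are $\eta>0$ and a continuous plurisubharmonic function $\psi$ on $\Omega$ with
\begin{equation}\label{barrier}
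-CR^{\eta}\le\psi<0 .
\end{equation}

Choose $a>0$, open sets $V_1,\dots,V_m$ covering $\overline\Omega$, and vectors $e_i$ of length at most one, with the following property. If $z\in\Omega\cap V_i$ and $0<\ep\le a$, then $z+\ep e_i\in\Omega$ and $\delta(z+\ep e_i)\ge\ep/2$. [Near the boundary $e_i$ is an inner normal, and in the interior $e_i=0$.] Since $R(z+\ep e_i)\ge\max(\ep/2,R(z)-\ep)$, we have
$$
\tfrac15(R(z)+\ep)\le R(z+\ep e_i)\le R(z)+\ep .
$$
Take $\chi_i\in C_0^\infty(V_i)$ with $0\le\chi_i\le1$ and $\max_i\chi_i=1$ on $\overline\Omega$. Take $A$ so large that every $2\chi_i+A|z|^2$ is plurisubharmonic, and consider
$$
\max_{i:\,z\in V_i}\bigl(-\log R(z+\ep e_i)+2\chi_i(z)+A|z|^2\bigr).
$$
Because $\log5<2$, the $i$-th term is never the largest where $\chi_i=0$. So this function is continuous and plurisubharmonic on $\Omega$. After adding a constant we obtain $v_\ep$ with
$$
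-C_0\le v_\ep+\log(1+R/\ep)\le0 ,
$$
where $C_0$ does not depend on $\ep$. For $\ep>a$ a constant function $v_\ep$ has the same property.

Put $C_1=C_0+\log2$ and $K=e^{2C_1}$. Then $v_\ep\ge-C_1$ where $R\le\ep$, and $v_\ep<-2C_1$ where $R\ge K\ep$. With $\ep_j=K^{-j}\diam\Omega$, define
$$
\psi(z):=\max\bigl\{2^{-j}v_{\ep_j}(z):\ j\ge0,\ R(z)\le\ep_{j-1}\bigr\}.
$$
Locally only finitely many terms occur. On the set $R=\ep_{j-1}$ the $j$-th term is strictly smaller than the preceding one. Hence $\psi$ is continuous, plurisubharmonic and negative. Also $\psi\ge-2^{-j}C_1$ where $R\le\ep_j$. This proves (\ref{barrier}).

Let $R'$ and $\psi'$ be the corresponding functions on $\Omega'$. We may use the same $\eta$ for both domains. The function $\max_k\psi\circ G_k$ extends to a negative plurisubharmonic function on $\Omega'$. By the Hopf lemma, applied to it and to $\psi'\circ F$,
\begin{equation}\label{hopf}
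\delta'\circ F\le CR^\eta,\qquad \delta\le C(R'\circ F)^\eta .
\end{equation}
The Cauchy estimates now give $|F'|\le C/R\le C(\delta'\circ F)^{-1/\eta}$. Thus $(\delta'\circ F)^{1+1/\eta}$ is locally Lipschitz with a uniform constant. It tends to $0$ at $b\Omega$, since $F$ is proper, and so it is at most $C\delta$. This is the first inequality of the theorem, with a new $\eta$.

For the second, fix $z\in\Omega$ and let $w=F(z)$. If $\ell$ is a linear form of norm one, then $\prod_k\ell(G_k-z)$ is holomorphic on $\Omega'$ and bounded by $(\diam\Omega)^d$. It vanishes at $w$ because $F$ is open. The Schwarz lemma on $B(w,R'(w))$ and a suitable choice of $\ell$ give
\begin{equation}\label{roots}
\dist\bigl(z,F^{-1}(w')\bigr)^d\le C\,\frac{|w'-w|}{R'(w)},\qquad w'\in B(w,\delta'(w))\setminus Z .
\end{equation}
Let $w'$ tend to a point of $b\Omega'$ nearest to $w$. Its preimages approach $b\Omega$, so $\delta(z)^d\le C\delta'(w)/R'(w)$. By (\ref{hopf}) we get $\delta(z)^{d+1/\eta}\le C\delta'(w)$.
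\end{proof}

\begin{cor}\label{jacobian}
The mean value of $\bigl|\log|u|\bigr|$ over $B(z,\delta(z)/4)$ is at most $C(1+|\log\delta(z)|)$, with $C$ independent of $z\in\Omega$.
\end{cor}

\begin{proof}
Write $\delta=\delta(z)$. By (\ref{roots}), the image of $B(z,\delta/8)$ contains almost every point of a ball of radius $c\,\delta^d\delta'(F(z))$. By Theorem \ref{distance} and a change of variables, there is then $z_1\in B(z,\delta/8)$ with $|u(z_1)|\ge c\,\delta^N$, for fixed $c,N>0$. On $B(z_1,\delta/2)\supset B(z,\delta/4)$ we have $|u|\le C\delta^{-n}$. The nonnegative superharmonic function $\log(C\delta^{-n}/|u|)$ has a mean value over $B(z_1,\delta/2)$ no larger than its value at $z_1$, and the result follows.
\end{proof}

\begin{remark}
For pseudoconvex domains Theorem \ref{distance} is a known consequence of the exhaustion functions of Diederich and Forn\ae ss, see \cite{DF1}, \cite{Ra}. The patching of translates comes from Kerzman and Rosay \cite{KR} and Demailly \cite{De}. For the passage to a power rate compare Harrington \cite{Ha} and Chen \cite{Che}. Our point is that these constructions apply to $R$ in place of $\delta$. They are carried out on $\Omega$, so no regularity of the envelope is needed.
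\end{remark}

\section{Smoothness of uniformly light maps}

Call $F$ {\em uniformly light} if for every $\ep>0$ there is $r>0$ with this property: whenever $B\subset\cn$ is a ball of radius at most $r$, each connected component of $F^{-1}(B)$ has diameter less than $\ep$.

A biholomorphic map whose inverse extends continuously to $\overline{\Omega'}$ is uniformly light. So is a proper map that has a continuous extension to $\overline\Omega$ with totally disconnected fibers. [Otherwise a Hausdorff limit of closures of components would be a nontrivial continuum in a fiber.]

\begin{thm}\label{main}
Every uniformly light proper holomorphic map $F:\Omega\to\Omega'$ belongs to $C^\infty(\overline\Omega)$.
\end{thm}

\begin{cor}\label{bihol}
Let $F:\Omega\to\Omega'$ be biholomorphic. If $F$ or $F^{-1}$ extends continuously to the boundary, then $F$ extends to a $C^\infty$ diffeomorphism of $\overline\Omega$ onto $\overline{\Omega'}$.
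\end{cor}

\begin{cor}\label{CR}
Let $M$ and $M'$ be compact connected $C^\infty$ real hypersurfaces in $\cn$, $n\ge2$. Every continuous CR map $M\to M'$ with finite fibers is $C^\infty$. If it is a homeomorphism, then it is a diffeomorphism.
\end{cor}

The theorem rests on three propositions. The first is a criterion for gaining one derivative, and has nothing to do with $F$.

\begin{prop}\label{criterion}
Let $s$ be a positive integer. There are a number $\theta>0$ and finitely many pairs $(V,\omega)$, with $V\subset\cn$ open and $\omega\in C_0^\infty(V)$, that depend only on $\Omega$ and $s$ and have the following property. Let $f\in W^{s-1}(\Omega)$ be holomorphic with values in a Hilbert space $\HH$. Suppose that for each pair there is a constant $C$ such that
\begin{equation}\label{key}
\Bigl|\int_\Omega\omega\,\la f,H\ra\Bigr|\le\theta\int_{\Omega\cap V}\delta^s|\nabla^sf|\,|H|+C\|\delta^sH\|_V
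\end{equation}
for all square integrable holomorphic $H:\Omega\cap V\to\HH$. Then $f\in W^s(\Omega)$.
\end{prop}

We shall take $\HH=\ell^2(\mathbb N^n)$. For $t>0$ set
$$
\Phi_t(w):=\Bigl(\frac{t^{|\alpha|/2}}{\sqrt{\alpha!}}\,w^\alpha\Bigr)_\alpha,\qquad f_t:=u\cdot(\Phi_t\circ F).
$$
The map $\Phi_t:\cn\to\HH$ is entire, and $\la\Phi_t(w),\Phi_t(w')\ra=e^{t\,w\cdot\overline{w'}}$.

\begin{prop}\label{estimate}
Let $F$ be uniformly light. Given $s\ge1$, $\theta>0$, an open set $V$ and $\omega\in C_0^\infty(V)$, there is $t_0$ such that $f=f_t$ satisfies (\ref{key}), for some $C$, whenever $t\ge t_0$ and $f_t\in W^{s-1}(\Omega)$.
\end{prop}

The last proposition is the division step of \cite{BC} and \cite{DF2}. We include a short proof based on Corollary \ref{jacobian}.

\begin{prop}\label{division}
If $uF^\alpha\in C^\infty(\overline\Omega)$ for every $\alpha$, then $F\in C^\infty(\overline\Omega)$.
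\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
We show by induction on $s$ that $f_t\in W^s(\Omega)$ for all $t>0$. For $s=0$ this holds because $u\in L^2(\Omega)$. Assume it for $s-1$. The number $\theta$ and the pairs in Proposition \ref{criterion} do not depend on $t$. So Proposition \ref{estimate} gives $f_t\in W^s(\Omega)$ for all large $t$. Decreasing $t$ multiplies each component of $f_t$ by a constant in $(0,1]$, and the conclusion follows for all $t$.

By the Sobolev lemma every $uF^\alpha$ is now in $C^\infty(\overline\Omega)$, and Proposition \ref{division} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
For $0<\ep<1$ let
$$
E:=\Bigl\|\frac{\delta}{\delta+\ep}\,\nabla^sf\Bigr\|_{L^2(\Omega)} .
$$
This is finite by the Cauchy estimates, and it is enough to bound it as $\ep\to0$. In this proof $A$ denotes constants that depend only on $\Omega$ and $s$, while $C$ may also depend on $f$. Neither depends on $\ep$. The use of a nearly normal holomorphic direction goes back to Barrett \cite{Ba2}.

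{\em Step 1: regularization.} Fix a boundary point. After a translation and a unitary map it is the origin, and near it
$$
\Omega=\{x>\varphi(z',y)\},\qquad z=(z',x+iy),\qquad|\varphi_y|\le\tfrac12 .
$$
Let $V_j=\{|(z',y)|<ja,\ |x-\varphi|<ja\}$. We take $a>0$ so small that this description holds near $\overline{V_7}$, and that $\delta$ is comparable to $\xi:=x-\varphi$ on $\Omega\cap V_7$. For a holomorphic function $h$ write $h'=\p h/\p z_n$ and $h_\sigma(z)=h(z',z_n+\sigma)$. We use the Cauchy estimates in the form
\begin{equation}\label{cauchy}
\|\delta^{l+1}(\delta+\ep)^m\nabla h\|_{V_j}\le A\|\delta^l(\delta+\ep)^mh\|_{V_{j+1}},
\end{equation}
for $0\le l\le s$ and $m=0,1$. We also use Hardy's inequality: the operator $g\mapsto\int_\xi^\infty g(\tau)\,d\tau/\tau$ is bounded on $L^2(0,\infty)$.

Fix $\alpha$ with $|\alpha|=s-1$ and put $q=\p^\alpha f\in L^2(\Omega)$. For $0<\sigma\le a$,
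\begin{equation}\label{translate}
\|q'_\sigma\|_{V_6}\le A(1+\ep/\sigma)E,\qquad\|q_\sigma-q\|_{V_6}\le A(\sigma+\ep)E .
\end{equation}
The first inequality holds because $\xi\ge\sigma$ at the translated points. For the second, let $g=\delta(\delta+\ep)^{-1}|q'|$ on $\Omega\cap V_7$ and $g=0$ elsewhere. On each line parallel to the $x$-axis,
$$
|q_\sigma-q|\le A\int_\xi^{\xi+\sigma}g(\tau)\,d\tau+A\ep\int_\xi^\infty g(\tau)\,\frac{d\tau}{\tau},
$$
and we apply the inequalities of Minkowski and Hardy.

Let $\kappa(\sigma)=\ep^{-2}\sigma e^{-\sigma/\ep}$, and define a holomorphic function on $\Omega\cap V_6$ by
$$
p:=\int_0^a\kappa(\sigma)\,q_\sigma\,d\sigma .
$$
We have $\kappa(0)=0$, $\kappa'(0)=\ep^{-2}$ and $\kappa+2\ep\kappa'+\ep^2\kappa''=0$. Integration by parts in $\sigma$ therefore gives
\begin{equation}\label{ode}
q\equiv p-2\ep p'+\ep^2p'',\qquad p''\equiv\int_0^a\kappa''(\sigma)\,(q_\sigma-q)\,d\sigma .
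\end{equation}
Here $\equiv$ means equality up to terms with a factor $\kappa(a)$ or $\kappa'(a)$, whose $L^2$ norms are $O(\ep^N)$ for every $N$. From (\ref{translate}) and (\ref{cauchy}) we obtain
\begin{equation}\label{pbounds}
\|p\|_{V_6}\le C,\qquad\|p'\|_{V_6}+\ep\|p''\|_{V_6}+\|\delta p''\|_{V_5}\le AE+C .
\end{equation}
Choose a real $\chi\in C_0^\infty(V_4)$ equal to $1$ on $V_3$. We shall estimate
$$
I:=\int_\Omega\chi^2\la q,p''\ra
$$
from below and from above.

{\em Step 2: the lower bound.} We substitute (\ref{ode}) for $q$. The integrations by parts below are justified by working with $p_\sigma$ and letting $\sigma\to0$, since $p$, $p'$ and $p''$ are square integrable.

The real vector field $T=\p_y+\varphi_y\p_x$ is tangent to $b\Omega$ and has divergence zero. On holomorphic functions $Th=\lambda h'$, where $\lambda=i+\varphi_y$. Hence
$$
\int_\Omega\chi^2\la p,p''\ra=\int_\Omega\frac{\chi^2}{\bar\lambda}\la p,Tp'\ra
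=-\int_\Omega\frac{\lambda}{\bar\lambda}\,\chi^2|p'|^2-\int_\Omega T\Bigl(\frac{\chi^2}{\bar\lambda}\Bigr)\la p,p'\ra .
$$
Here $\re(-\lambda/\bar\lambda)=(1-\varphi_y^2)/(1+\varphi_y^2)\ge1/2$, and the last integral has modulus at most $C(E+1)$. In the next term the boundary contribution has the favorable sign:
$$
-2\ep\re\int_\Omega\chi^2\la p',p''\ra=-\ep\int_\Omega\chi^2\,\p_x|p'|^2\ge\ep\int_\Omega\p_x(\chi^2)\,|p'|^2 .
$$
Using (\ref{pbounds}) we conclude that
\begin{equation}\label{lower}
\tfrac12\|p'\|_{V_3}^2+\ep^2\|p''\|_{V_3}^2\le|I|+A\ep E^2+C(E+1).
\end{equation}

{\em Step 3: the upper bound.} Let $b_l=\xi_{z_l}/\xi_{\bar z_n}$. The fields $T_l=\p_{z_l}-b_l\p_{\bar z_n}$ annihilate $\xi$, so they can be integrated by parts without boundary terms. For holomorphic $h$ and $H$,
$$
T_l\la h,H\ra=\la\p_{z_l}h,H\ra-b_l\la h,H'\ra .
$$
Suppose that $H$ is holomorphic near $\overline{\Omega\cap V_5}$. Since $f\in W^{s-1}(\Omega)$, we may integrate by parts $s-1$ times to get
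$$
\int_\Omega\chi^2\la q,H\ra=\sum_{j=0}^{s-1}\int_\Omega\omega_j\,\la f,\p_{z_n}^jH\ra ,
$$
where the functions $\omega_j\in C_0^\infty(V_4)$ depend only on $\chi$, $\varphi$ and $\alpha$. The pairs $(V_4,\omega_j)$ are the ones for which we require (\ref{key}). By (\ref{key}), the Schwarz inequality and (\ref{cauchy}),
$$
\Bigl|\int_\Omega\chi^2\la q,H\ra\Bigr|\le(A\theta E+C)\,\|(\delta+\ep)H\|_{V_5}.
$$
[Here (\ref{cauchy}) is iterated on boxes lying between $V_4$ and $V_5$.] Take $H=p''_\sigma$ and let $\sigma\to0$. Then (\ref{pbounds}) yields
\begin{equation}\label{upper}
|I|\le A\theta E^2+C(E+1).
\end{equation}

{\em Step 4: conclusion.} Hardy's inequality, applied to $\nabla p$ times a cut-off function, and (\ref{cauchy}) give
$$
\|\nabla p\|_{V_1}\le A\|\delta\nabla p'\|_{V_2}+A\|\delta\nabla p\|_{V_2}\le A\|p'\|_{V_3}+C .
$$
By (\ref{cauchy}) and (\ref{ode}),
$$
\Bigl\|\frac{\delta}{\delta+\ep}\nabla(q-p)\Bigr\|_{V_1}\le\frac A\ep\|q-p\|_{V_2}\le A\|p'\|_{V_3}+A\ep\|p''\|_{V_3}+C .
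$$
Together with (\ref{lower}) and (\ref{upper}), these show that
$$
\Bigl\|\frac{\delta}{\delta+\ep}\nabla q\Bigr\|^2_{V_1}\le A(\theta+\ep)E^2+C(E+1).
$$
Sum over $\alpha$ and over finitely many boxes $V_1$ that cover $b\Omega$. The remaining compact part of $\Omega$ contributes at most $C$. Thus
$$
E^2\le A(\theta+\ep)E^2+C(E+1).
$$
If $\theta$ is chosen with $A\theta\le1/2$, then $E$ stays bounded as $\ep\to0$.
\end{proof}

Two lemmas are needed for Proposition \ref{estimate}. The first is a local form of Bell's argument \cite{Be}, and it is here that Theorem \ref{distance} enters.

\begin{lem}\label{bell}
{\rm(a)} Let $D$ be a smoothly bounded domain with boundary distance $\delta_D$, let $O\subset D$ be open, and let $H:O\to\HH$ be holomorphic and square integrable. Let $\phi:D\to\HH$ be smooth, with its support in $D$ contained in $O$, and suppose that $\delta_D^{|\alpha|}\p^\alpha\phi\in L^2(D)$ for $|\alpha|\le s$. Then
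$$
\Bigl|\int_O\la\phi,H\ra\Bigr|\le C(D,s)\sum_{|\alpha|\le s}\int_O\delta_D^s\,|\p^\alpha\phi|\,|H| .
$$

{\rm(b)} Let $B\subset\cn$ be a ball, $W$ a component of $F^{-1}(B)$, and $g\in C_0^\infty(B,\HH)$. For every $s$ there is $C$ such that
$$
\Bigl|\int_W\la u\cdot(g\circ F),H\ra\Bigr|\le C\|\delta^sH\|_W
$$
for all square integrable holomorphic $H:W\to\HH$.
\end{lem}

\begin{proof}
(a) Let $\varrho$ be a defining function for $D$. Choose $a_j,b\in C^\infty(\overline D)$ with $\sum a_j\varrho_{z_j}+b\varrho=1$, and put $L\psi=\sum\p_{z_j}(a_j\psi)$. Let $k<s$, and let $\psi$ be a combination of the $\p^\alpha\phi$, $|\alpha|\le k$, with coefficients in $C^\infty(\overline D)$. Since $H$ is holomorphic, $\la L(\varrho^{k+1}\psi),H\ra$ is a divergence. Its integral is zero, because cutting off at distance $\sigma$ from $bD$ produces an error of order $\int_{\delta_D<\sigma}\delta_D^k|\psi||H|$, which tends to $0$. Hence
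$$
\int_O\varrho^k\la\psi,H\ra=\int_O\varrho^{k+1}\Bigl\la b\psi-\frac{L\psi}{k+1},H\Bigr\ra .
$$
Apply this for $k=0,\dots,s-1$.

(b) On $(B\cap\Omega')\setminus Z$ let $\widetilde H=\sum U_k\cdot(H\circ G_k)$, the sum being over the branches with values in $W$. This function is holomorphic and square integrable, so it extends to $B\cap\Omega'$. A change of variables turns our integral into $\int_{B\cap\Omega'}\la g,\widetilde H\ra$. By (a), for every $N$ its modulus is at most
$$
C\|(\delta')^N\widetilde H\|_{L^2(B\cap\Omega')}\le C\|(\delta'\circ F)^NH\|_W\le C\|\delta^{\eta N}H\|_W .
$$
Take $N\ge s/\eta$.
\end{proof}

The second lemma is the reason for introducing $f_t$. When $t$ is large, multiplication by a smooth function of $F$ almost commutes with differentiation of $f_t$, however irregular $F$ may be.

\begin{lem}\label{fock}
Let $g\in C_0^\infty(\cn)$, $|\alpha|\le s$ and $t\ge s$. Then, at every point of $\Omega$,
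$$
\bigl|\p^\alpha\bigl((g\circ F)f_t\bigr)-(g\circ F)\,\p^\alpha f_t\bigr|\le C(n,s)\,t^{-1/2}\|g\|_{C^s}\,|\p^\alpha f_t| .
$$
\end{lem}

\begin{proof}
Fix $z_0\in\Omega$ and let $w_0=F(z_0)$. The function $\Psi(w)=e^{-t(w-w_0)\cdot\overline{w_0}}\,\Phi_t(w)$ satisfies
$$
\la\Psi(w),\Psi(w')\ra=e^{t|w_0|^2}e^{t(w-w_0)\cdot\overline{(w'-w_0)}} .
$$
So in the expansion $\Psi(w)=\sum_\mu(w-w_0)^\mu v_\mu$ the vectors $v_\mu$ are orthogonal, and $|v_\mu|^2=e^{t|w_0|^2}t^{|\mu|}/\mu!$. Put
$$
a_\mu:=\p^\alpha\bigl(u\,e^{t(F-w_0)\cdot\overline{w_0}}(F-w_0)^\mu\bigr)(z_0).
$$
Then $a_\mu=0$ for $|\mu|>s$, and for every $\beta$
$$
\bigl|\p^\alpha\bigl((F-w_0)^\beta f_t\bigr)(z_0)\bigr|^2=\sum_\mu|a_{\mu+\beta}|^2|v_\mu|^2 .
$$
If $|\mu+\beta|\le s$, then $|v_\mu|^2\le(s/t)^{|\beta|}|v_{\mu+\beta}|^2$. Comparing with the case $\beta=0$, we find
\begin{equation}\label{small}
\bigl|\p^\alpha\bigl((F-w_0)^\beta f_t\bigr)(z_0)\bigr|\le(s/t)^{|\beta|/2}\,|\p^\alpha f_t(z_0)| .
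\end{equation}

Now expand $g$ to order $s$ at $w_0$. The remainder does not contribute to $\p^\alpha((g\circ F)f_t)(z_0)$. Neither do the terms containing a component of $\overline{F-w_0}$, since such a factor commutes with $\p^\alpha$ and vanishes at $z_0$. Therefore
$$
\p^\alpha\bigl((g\circ F)f_t\bigr)(z_0)=\sum_{|\beta|\le s}\frac{\p^\beta g(w_0)}{\beta!}\,\p^\alpha\bigl((F-w_0)^\beta f_t\bigr)(z_0).
$$
Apply (\ref{small}) to the terms with $\beta\ne0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{estimate}]
Let $\theta_1>0$, to be fixed below. Choose $\ep>0$ smaller than the distance from the support of $\omega$ to the complement of $V$, and such that $|\omega(z)-\omega(\tilde z)|\le\theta_1$ when $|z-\tilde z|\le\ep$. Let $r$ correspond to $\ep$ in the definition of uniform lightness.

Cover $\overline{\Omega'}$ by finitely many balls $B_j$ of radius at most $r$, with each $B_j\cap\Omega'$ connected. Let $\chi_j\in C_0^\infty(B_j)$ be nonnegative, with sum $1$ on $\overline{\Omega'}$. Each component $W$ of $F^{-1}(B_j)$ is mapped properly onto $B_j\cap\Omega'$, so there are at most $d$ of them. Pick $z_W\in W$, and define
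$$
\widetilde\omega:=\sum_j\sum_W\omega(z_W)\,\mathbf 1_W\cdot(\chi_j\circ F).
$$
This function is smooth on $\Omega$, and $|\omega-\widetilde\omega|\le\theta_1$. The components with $\omega(z_W)\ne0$ lie in $V$. Lemma \ref{bell}(b), with $g=\chi_j\Phi_t$, thus gives
\begin{equation}\label{good}
\Bigl|\int_\Omega\widetilde\omega\,\la f_t,H\ra\Bigr|\le C\|\delta^sH\|_V .
\end{equation}

Near any point of $\Omega$ we have $\widetilde\omega=g\circ F$, where $g$ is one of finitely many linear combinations of the $\chi_j$. Let $\phi=(\omega-\widetilde\omega)f_t$. By Lemma \ref{fock} and the Leibniz rule, for $t\ge s$,
$$
\sum_{|\alpha|\le s}|\p^\alpha\phi|\le A\bigl(\theta_1+C_1t^{-1/2}\bigr)|\nabla^sf_t|+C\sum_{j<s}|\nabla^jf_t| .
$$
Here $A$ depends only on $n$ and $s$, and $C_1$ does not depend on $t$. In the same way $|\p^\alpha\phi|\le C\sum_{j\le|\alpha|}|\nabla^jf_t|$, so that $\delta^{|\alpha|}\p^\alpha\phi\in L^2(\Omega)$. Since $f_t\in W^{s-1}(\Omega)$, Lemma \ref{bell}(a) yields
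$$
\Bigl|\int_\Omega\la\phi,H\ra\Bigr|\le A'\bigl(\theta_1+C_1t^{-1/2}\bigr)\int_{\Omega\cap V}\delta^s|\nabla^sf_t|\,|H|+C\|\delta^sH\|_V ,
$$
with $A'$ depending only on $\Omega$ and $s$. Take $\theta_1=\theta/(2A')$, and then $t_0\ge s$ with $C_1t_0^{-1/2}\le\theta_1$. Adding (\ref{good}) gives (\ref{key}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{division}]
Let $h$ be a component of $F$. We show by induction on $m$ that $|\nabla^mh|\le C_{m,\ep}\,\delta^{-\ep}$ for every $\ep>0$. This implies $h\in C^\infty(\overline\Omega)$, and it is clear for $m=0$.

Assume it for all orders below $m$. Fix $z\in\Omega$, write $\delta=\delta(z)$, and let $P$ be the Taylor polynomial of $h$ at $z$ of degree $m-1$. Its coefficients are $O(\delta^{-\ep})$. For a positive integer $N$, the function $u(h-P)^N$ vanishes to order $mN$ at $z$. By the binomial formula and the hypothesis, its derivatives of order $mN$ are $O(\delta^{-N\ep})$. Hence
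$$
|u|\,|h-P|^N\le C\delta^{N(m-\ep)}\qquad\text{on }B(z,\delta/4).
$$
Take logarithms and average over balls of radius $\delta/8$. Since $\log|h-P|$ is subharmonic, Corollary \ref{jacobian} gives $|h-P|\le C\delta^{m-\ep-C_0/N}$ on $B(z,\delta/8)$, with $C_0$ independent of $N$. By the Cauchy estimates $|\nabla^mh(z)|\le C\delta^{-\ep-C_0/N}$. As $\ep$ and $N$ are arbitrary, the induction is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bihol}]
By symmetry we may assume that $F^{-1}$ extends continuously. Then $F$ is uniformly light, hence smooth on $\overline\Omega$. This makes $F^{-1}$ uniformly light, hence smooth on $\overline{\Omega'}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CR}]
Let $\Omega$ and $\Omega'$ be the domains bounded by $M$ and $M'$. By the Hartogs--Bochner theorem the map extends to $F\in C(\overline\Omega)$, holomorphic in $\Omega$. A fiber of $F$ in $\Omega$ has only finitely many limit points on $M$. By the maximum principle it has no component of positive dimension. So $F$ is open on $\Omega$, and the boundary of the bounded open set $F(\Omega)$ lies in $M'$. Since $\cn\setminus\overline{\Omega'}$ is connected, $F(\Omega)\subset\Omega'$. Thus $F:\Omega\to\Omega'$ is proper, with finite fibers on $\overline\Omega$, and Theorem \ref{main} applies.

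Suppose now that $F$ is injective on $M$. Choose $z_0\in M$ with $u(z_0)\ne0$. Points near $F(z_0)$ have all their preimages near $z_0$, where $F$ is injective. Hence $d=1$, and Corollary \ref{bihol} applies.
\end{proof}

\section{Domains of finite type}

We now come to the case in which no hypothesis on the map is needed.

\begin{thm}\label{finitetype}
Let $\Omega$ and $\Omega'$ be bounded domains in $\cn$ with $C^\infty$ boundaries, and let $\Omega$ be of finite type. Then every proper holomorphic map $F:\Omega\to\Omega'$ belongs to $C^\infty(\overline\Omega)$. If $F$ is biholomorphic, it extends to a diffeomorphism of the closures.
\end{thm}

The type is used only through the next lemma. Its proof follows D'Angelo's proof that finite type is an open condition \cite{DA}. For a related use of his ideals on pseudoconvex domains see Edigarian \cite{Ed}.

\begin{lem}\label{discs}
If $\Omega$ is of finite type, there are $C,\tau>0$ such that $|\phi'(0)|\le C\sigma^\tau$ for every holomorphic map $\phi$ of the unit disc into $\Omega$ with $\delta\circ\phi\le\sigma$.
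\end{lem}

\begin{proof}
We use the following fact \cite[Theorem 2.7]{DA}. Let $\OO$ be the ring of holomorphic germs at $0\in\cn$ and $\mathcal I$ a proper ideal. If $\min_{g\in\mathcal I}\ord(g\circ\gamma)\le\Delta\ord\gamma$ for every nonconstant curve $\gamma$ through $0$, then $\dim\OO/\mathcal I\le\Delta^n$.

By compactness we may assume that $\sigma$ is small and that $\phi(0)$ is close to a given boundary point. We take this point as the origin and call its type $\Delta$. Fix an integer $m\ge\Delta^n$, let $k=2m$, and let $J_0$ be the Taylor polynomial of $\varrho$ at $0$ of degree $k$. We claim that if $J$ is a real polynomial of degree at most $k$ close enough to $J_0$, then no curve $\gamma$ with $\gamma(0)=0$ and $\gamma'(0)\ne0$ satisfies $J\circ\gamma=O(|\zeta|^{k+1})$.

Suppose instead that there are such pairs $(J_\nu,\gamma_\nu)$ with $J_\nu\to J_0$. Then $J_\nu(0)=0$. A real polynomial $J=2\re h+\sum_{\alpha,\beta\ne0}c_{\alpha\beta}z^\alpha\bar z^\beta$ of degree at most $k$, with $h$ holomorphic and $h(0)=0$, can be written as
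$$
J=2\re h+|P|^2-|Q|^2,\qquad P_\beta,\,Q_\beta=\tfrac12\Bigl(\sum_\alpha c_{\alpha\beta}z^\alpha\pm z^\beta\Bigr),\quad1\le|\beta|\le k .
$$
The pure terms of $J_\nu\circ\gamma_\nu$ show that $h_\nu\circ\gamma_\nu=O(\zeta^{m+1})$. The mixed terms show that the Taylor coefficients of orders $1,\dots,m$ of $P_\nu\circ\gamma_\nu$ and of $Q_\nu\circ\gamma_\nu$ have the same Gram matrix. So $(P_\nu-S_\nu Q_\nu)\circ\gamma_\nu=O(\zeta^{m+1})$ for some unitary matrix $S_\nu$.

Let $\mathcal I_\nu$ be the ideal generated by $h_\nu$ and the components of $P_\nu-S_\nu Q_\nu$, and let $\mathfrak m$ be the maximal ideal. Composition with $\gamma_\nu$ maps $\OO/(\mathcal I_\nu+\mathfrak m^{m+1})$ onto $\mathbb C\{\zeta\}/(\zeta^{m+1})$, so the former has dimension greater than $m$. Pass to a subsequence with $S_\nu\to S$. Since the rank of a linear map cannot increase in a limit, the ideal $\mathcal I=(h_0,P_0-SQ_0)$ satisfies $\dim\OO/\mathcal I>m$. On the other hand, as $k\ge\Delta$, every nonconstant curve through $0$ satisfies
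$$
\min_{g\in\mathcal I}\ord(g\circ\gamma)\le\ord(J_0\circ\gamma)=\ord(\varrho\circ\gamma)\le\Delta\ord\gamma .
$$
So $\dim\OO/\mathcal I\le m$. This contradiction proves the claim.

Now let $J$ range over a small closed ball about $J_0$. Let $\gamma$ range over the polynomial curves of degree at most $k$ with $\gamma(0)=0$ and coefficients bounded by $\diam\Omega$. Write $j^k(J\circ\gamma)$ for the $k$-jet at $0$. On this compact semialgebraic set the jet vanishes only where $\gamma'(0)=0$. By the \L ojasiewicz inequality \cite[Corollary 2.6.7]{BCR}, there are $C$ and $N$ with
$$
|\gamma'(0)|^N\le C\,|j^k(J\circ\gamma)| .
$$
Take for $J$ the Taylor polynomial of $\varrho(\phi(0)+\cdot)$, and for $\gamma$ that of $\phi-\phi(0)$. Then $j^k(J\circ\gamma)=j^k(\varrho\circ\phi)$. On the disc $|\zeta|\le\sigma^{1/(k+1)}$ this polynomial is $O(\sigma)$, so its coefficients are $O(\sigma^{1/(k+1)})$. The lemma follows.
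\end{proof}

\begin{proof}[Proof of Theorem \ref{finitetype}]
By Theorem \ref{main} and Corollary \ref{bihol}, it suffices to show that $F$ is uniformly light. For $1\le i\le n$ let
$$
P_i(X,w):=\prod_{k=1}^d\bigl(X-G_{k,i}(w)\bigr),
$$
where $G_{k,i}$ is the $i$-th component of $G_k$. The coefficients of $P_i$ are bounded holomorphic functions on $\Omega'$. We first prove that each coefficient $S$ is uniformly continuous.

Let $w_0\in\Omega'$, with $\ep=\delta'(w_0)$ small. Below, $N$ denotes various constants independent of $w_0$. Since $\sum|U_k|^2$ is integrable, there is $w_1\in B(w_0,\ep/4)\setminus Z$ with $|U_k(w_1)|\le C\ep^{-n}$ for all $k$. At the points $G_k(w_1)$ we therefore have $|u|\ge\ep^N$, and also $\delta\ge\ep^N$ by Theorem \ref{distance}. The Cauchy estimates for $F'$ and $F''$ then show that $F$ is injective on a ball of radius $\ep^N$ about each of these points. So their mutual distances are at least $\ep^N$.

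For a suitable linear form $\ell$ of norm one, the holomorphic function
$$
D:=\prod_{k\ne l}\frac{\ell(G_k-G_l)}{\diam\Omega}
$$
thus satisfies $|D(w_1)|\ge\ep^N$. It also satisfies $|D|\le1$ on $\Omega'$ and vanishes on $Z$. [If $d=1$, then $D=1$ and $Z$ is empty.] By subharmonicity on $B(w_1,\ep/2)$, the mean value of $\log(1/|D|)$ over $B(w_0,\ep/4)$ is at most $C\log(1/\ep)$.

Let $\Pi$ be the polydisc with center $w_0$ and radius $\ep/(16n)$. Fix a coordinate direction, write $\p$ for the derivative in that direction, and slice $\Pi$ into discs $\Lambda$ parallel to it. Let $\nu(\Lambda)$ be the number of zeros of $D$ in the concentric disc $2\Lambda$. Testing the Laplacian of $\log|D|$ against a cut-off function, we see that $\nu(\Lambda)$ is at most a constant times the mean of $\log(1/|D|)$ over $4\Lambda$. So the average of $\nu(\Lambda)$ over the slices is at most $C\log(1/\ep)$.

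For $w\in\Lambda$, let $r(w)$ be the radius of the largest disc about $w$ in $2\Lambda$ that contains no zero of $D$. On that disc the $G_k$ are single valued. By Theorem \ref{distance} they take values in $\{\delta\le C\ep^\eta\}$. Lemma \ref{discs} gives $|\p G_k(w)|\le C\ep^{\eta\tau}/r(w)$, and the same bound follows for $|\p S(w)|$. The mean of $1/r$ over $\Lambda$ is at most $C(1+\nu(\Lambda))/\ep$. Since $\p S(w_0)$ is the mean of $\p S$ over $\Pi$,
$$
|\nabla S(w_0)|\le C\ep^{\eta\tau-1}\log(1/\ep).
$$
By the Hardy--Littlewood lemma, $S$ is H\"older continuous on $\Omega'$.

Finally, let $\sigma>0$. If a ball $B$ has small enough radius and $w\in B\cap\Omega'$, then for all $z\in F^{-1}(B)$ and all $i$
$$
|P_i(z_i,w)|=|P_i(z_i,w)-P_i(z_i,F(z))|<\sigma^d .
$$
So $z_i$ lies within $\sigma$ of one of the $d$ roots of $P_i(\cdot,w)$. A connected subset of $F^{-1}(B)$ therefore has diameter at most $2d\sqrt n\,\sigma$. Hence $F$ is uniformly light.
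\end{proof}

{\bf Final Remarks.}
Pseudoconvexity can also be dropped from the theorem of \cite{BC} and \cite{DF2} in its general form: if $\Omega$ satisfies Condition R, then every proper holomorphic map $F:\Omega\to\Omega'$ is smooth on $\overline\Omega$. Indeed, the Bergman kernel $K(\cdot,z)$ is the projection of a radial bump function supported in $B(z,\delta(z)/2)$. So Condition R gives, for each $\beta$, a bound $|\p_\zeta^\beta K(\zeta,z)|\le C\delta(z)^{-s}$ that is uniform in $\zeta$. Apply Lemma \ref{bell}(b) with $B\supset\overline{\Omega'}$, with $g=w^\alpha$ near $\overline{\Omega'}$, and with $H=\overline{\p^\beta_\zeta K(\zeta,\cdot)}$. It shows that all derivatives of $uF^\alpha$ are bounded, and Proposition \ref{division} applies.

The results of Section 3 are global in nature. On the hyperplane $\operatorname{Im}z_n=0$, every homeomorphism of the variable $\re z_n$ defines a CR homeomorphism, so Corollary \ref{CR} has no local version.

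We have not proved (\ref{problem}) for all smoothly bounded domains. By Theorem \ref{main}, it would be enough to show that $F$ is uniformly light when $\Omega$ has points of infinite type. For biholomorphic maps, Corollary \ref{bihol} shows that in any counterexample both the map and its inverse must fail to extend continuously to the boundary.

\end{document}
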